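\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem-A}{Theorem A}
\newtheorem*{theorem-B}{Theorem B}
\numberwithin{equation}{section}
\def\bbC{\mathbb C}\def\bbD{\mathbb D}\def\bbL{\mathbb L}\def\bbP{\mathbb P}
\def\calA{\mathcal A}\def\calB{\mathcal B}\def\calD{\mathcal D}\def\calE{\mathcal E}
\def\calF{\mathcal F}\def\calG{\mathcal G}\def\calK{\mathcal K}\def\calM{\mathcal M}
\def\calN{\mathcal N}\def\calO{\mathcal O}\def\calP{\mathcal P}\def\calS{\mathcal S}
\def\calT{\mathcal T}\def\calV{\mathcal V}
\def\fs{\mathfrak s}\def\bfj{\mathbf j}\def\bfR{\mathbf R}\def\bfZ{\mathbf Z}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
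\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Rad}{Rad}
\def\Shv{\mathrm{Shv}}\def\Perv{\mathrm{Perv}}\def\Bun{\mathrm{Bun}}\def\Loc{\mathrm{Loc}}
\def\Coh{\mathrm{Coh}}\def\IndCoh{\mathrm{IndCoh}}\def\QCoh{\mathrm{QCoh}}
\def\Nilp{\mathrm{Nilp}}\def\Cl{\mathrm{Cl}}\def\Sat{\mathrm{Sat}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1 :} \emph{#2}\smallskip\par}

\title[Coherent categorification of automorphic sheaves]{Coherent categorification of automorphic sheaves : the perverse t-structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the image of the perverse t-structure under the Betti geometric Langlands equivalence, for every semisimple group $G$ and every curve of genus at least two. The compact projective perverse sheaves with nilpotent singular support on $\Bun_G$ correspond to a class of maximal Cohen-Macaulay sheaves on the character stack. We construct these sheaves locally from perverse coherent sheaves on nilpotent cones. It follows that the irreducible perverse sheaves with nilpotent singular support are classified by Arthur parameters, that each block is Koszul, and that the Hecke functors are computed by a coherent formula.
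\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results of the paper}
Let $C$ be a compact connected Riemann surface of genus $g\geqslant2$. Let $G$ be a connected semisimple complex group, with Langlands dual $\check G$. Let $\Shv$ be the derived category of all sheaves of complex vector spaces on $\Bun_G(C)$ with singular support in the global nilpotent cone. Let $\Perv$ be the heart of its perverse t-structure. Let $\Loc$ be the stack of $\check G$-local systems on $C$. The proof of the geometric Langlands conjecture \cite{GLC} gives an equivalence
$$\bbL:\Shv\to\IndCoh_\Nilp(\Loc).$$
This functor is far from being t-exact. For instance, it sends the constant sheaf to a nonzero object whose cohomology sheaves all vanish \cite{Ber}. So it does not tell which objects are perverse, nor what the irreducible perverse sheaves are. We answer both questions.

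Let $\sigma:\pi_1(C)\to\check G$ be semisimple, and let $S$ be its centralizer, with Lie algebra $\fs$. Then $X=H^1(C,\check{\mathfrak g}_\sigma)$ is a symplectic representation of $S$, with a moment map $\mu:X\to\fs^*$. Near $\sigma$, the stack $\Loc$ looks like $[Y/S]$, where $Y=\mu^{-1}(0)$. The Koszul dual of $\bbC[Y]$ is the Clifford algebra $\Cl$ generated over $\bbC[\fs]$ by $X$, with the relations $x^2=\mu(x)$. We consider the complexes of $\Cl$-modules which are perverse coherent sheaves on the nilpotent cone of $\fs$. We show that Koszul duality takes each simple one $M$, with a suitable grading shift, to a maximal Cohen-Macaulay sheaf $\calE_M$ on $[Y/S]$.

Call an object of $\Coh_\Nilp(\Loc)$ \emph{canonical} if its completion at each semisimple $\sigma$ is a direct sum of sheaves $\calE_M$. This notion does not involve $\Bun_G$, nor the complex structure of $C$. Call $P\in\Shv$ \emph{compact projective} if it is compact and $\RHom(P,-)$ is t-exact.

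\begin{theorem-A}\hfill
\begin{itemize}
\item[(a)] $\bbL$ identifies the compact projective objects of $\Shv$ with the canonical sheaves on $\Loc$.
\item[(b)] An object $\calF\in\Shv$ is perverse if and only if $\Ext^i(\calE,\bbL\calF)=0$ for all $i\neq0$ and all canonical sheaves $\calE$.
\item[(c)] $\Shv$ is the derived category of the Abelian category $\Perv$.
\end{itemize}
\end{theorem-A}

An \emph{Arthur parameter} is a homomorphism $\psi:\pi_1(C)\times SL_2\to\check G$ which is algebraic on $SL_2$ and whose restriction $\sigma$ to $\pi_1(C)$ is semisimple. Let $S_\psi$ be its centralizer, and let $e\in\fs$ be the nilpotent element given by $SL_2$. For a representation $V$ of $\check G$, let $\mathrm H_V$ be the Hecke functor at a point of $C$. Let $V_k$ be the weight $k$ subspace of $V$ for the torus of $SL_2$.

\begin{theorem-B}\hfill
\begin{itemize}
\item[(a)] There is a bijection $(\psi,\rho)\mapsto IC(\psi,\rho)$ from the conjugacy classes of pairs consisting of an Arthur parameter and an irreducible representation of $S_\psi$, to the irreducible perverse sheaves on $\Bun_G$ with nilpotent singular support.
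\item[(b)] The block of $\Perv$ attached to $\sigma$ is the category of torsion modules over a Koszul algebra which depends only on $g$ and on the subgroup $S\subset\check G$.
\item[(c)] Let $M$, $M'$ be the Clifford modules attached to $(\psi,\rho)$, $(\psi',\rho')$, where $\psi$ and $\psi'$ have the same restriction $\sigma$. Then
$$[{}^p\!H^k(\mathrm H_VIC(\psi,\rho)):IC(\psi',\rho')]=[V^*\otimes M':M\la k\ra].$$
This is zero unless $e\in\overline{Se'}$. If $\psi'=\psi$, it is $\dim\Hom_{S_\psi}(\rho',V_k\otimes\rho)$.
\end{itemize}
\end{theorem-B}

The labelling in (a) depends on the choice of an $S$-stable Lagrangian decomposition of $X$ for each class of $\sigma$. Part (c) shows that the $SL_2$ of the parameter records the perverse degrees of the Hecke functors.

The proof has three parts. In \S\S2--3 we prove a weight estimate for perverse coherent sheaves, and deduce that the $\calE_M$ form a tilting family. In \S4 we prove that an object of $\Coh_\Nilp(\Loc)$ is canonical if it has no higher self-extensions and is fixed by a Hermitian duality. That duality does not fix $\sigma$, and we compensate by rotating the Higgs field of $\sigma$. In \S5 we check both conditions for the objects which corepresent microstalks.

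\subsection{Background and perspectives}
Shan, Varagnolo and Vasserot \cite{SVV} compared modules over the extension algebra of intersection complexes on $\Bun_{GL_r}(\bbP^1)$ with perverse coherent sheaves on the nilpotent cone. They viewed this as a mixed form of the Langlands correspondence for $\bbP^1$, and as a first case of a comparison between constructible and coherent categorifications of Hall algebras. For $\bbP^1$ we have $X=0$ and $\Cl=\bbC[\fs]$. Our theorems are the analogue of their result in higher genus, for all semisimple groups and all parameters.

If $\check G=SL_n$ then, up to the center, $[Y/S]$ is the stack of modules over the preprojective algebra of the Ext-quiver of $\sigma$, and $\Cl$ is the enveloping algebra of the Lie superalgebra in \cite[\S1.2]{SVV}. For the trivial local system, the Hall algebras of the two sides were compared in \cite{SV}. A relation between the categories was suggested in \cite[\S1.4]{C}.

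We do not treat curves of genus one or groups with a center of positive dimension, for which $\Loc$ is a derived stack. Nor do we treat ramified or $\ell$-adic sheaves.

\subsection{Relation to previous works}
F\ae rgeman and Raskin \cite{FR} proved that the Whittaker coefficients are t-exact on nilpotent sheaves. With \cite{GLC}, this describes the t-structure on the tempered quotient and the perverse sheaves with irreducible $\sigma$. To our knowledge no description was known beyond the tempered quotient. The local model for Theorem A is the relation between perverse sheaves on affine flag varieties and the noncommutative Springer resolution \cite{B16,BM}.

The t-structure on Clifford modules is the Koszul-perverse t-structure of Cautis and Williams \cite{CW,C}, and our duality is a variant of the bar involution in \cite[\S1.5]{C}. In \S2 we use the Radon and Satake functors as in \cite{Laf,SVV}, and the stratified structure of extension algebras from \cite{Ka}. Theorem \ref{thm:P}(a),(b) is in substance due to Bezrukavnikov, see \cite{B03,B09}; we reprove it because the same construction gives (c). Lemma \ref{lem:H} is a geometric case of the purity theorem of \cite{CKS,KK}. The pairing in \S\ref{sec:dual} is modelled on \cite{AGK2}. The facts we use about $\bbL$ are stated in Theorem \ref{thm:GL}.

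\subsection{Convention}
Derived categories are stable $\infty$-categories. The grading shift is given by $(M\la1\ra)_a=M_{a+1}$. We write $\Hom^\bullet$ for the sum of the spaces $\Hom(-,-[i])$. A \emph{Cartan involution} $\kappa$ of a complex reductive group, possibly disconnected, is the conjugation with respect to a maximal compact subgroup. Pullback by $\kappa$ is antilinear, and $\kappa^*V\simeq V^*$ for each representation $V$.

\section{Perverse coherent sheaves on the nilpotent cone}

\subsection{Weights}
Let $S$ be a complex reductive group, possibly disconnected, with a Cartan involution $\kappa$. Grade $\bbC[\fs]$ with the linear forms in degree $2$. Let $D$ be the bounded derived category of finitely generated graded $S$-equivariant $\bbC[\fs]$-modules. Let $D_\calN$ be the subcategory of complexes supported on the nilpotent cone $\calN$. Let $\bbD$ be Grothendieck duality, normalized by $\bbD\bbC=\bbC$, and set $\beta=\kappa^*\bbD$.

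We equip $D_\calN$ with the middle perverse t-structure \cite{AB,B03}, normalized so that $\bbC$ lies in the heart $\calP$. It is bounded. The category $\calP$ has finite length and is stable under $\la1\ra$, $\bbD$, $\kappa^*$ and tensor products with representations. Up to grading shift, its simple objects are the intermediate extensions $L(e,\rho)$. They are indexed by the conjugacy classes of pairs consisting of an $\mathfrak{sl}_2$-triple $(e,h,f)$ and an irreducible representation $\rho$ of its centralizer.

The orbits are symplectic, so $\bbD$ replaces $\rho$ by $\rho^*$. We may choose the triple so that its span is $\kappa$-stable, and then $\kappa$ is a Cartan involution of the centralizer. Hence $\beta L(e,\rho)$ is a grading shift of $L(e,\rho)$.

We say that a simple object $L$ is \emph{balanced} if $\beta L\simeq L$. An object of $\calP$ has \emph{weights} $\geqslant w$ if its composition factors are of the form $L\la-a\ra$ with $L$ balanced and $a\geqslant w$. The tautological element $\xi\in\fs\otimes\bbC[\fs]$ acts on $N\otimes L$, with degree $2$, for any representation $N$. Let $\xi_i$ be its action on the $i$-th factor of $N^{\otimes n}\otimes L$. For $J\subset[1,n]$ set $\xi_J=\prod_{i\in J}\xi_i$.

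\begin{theorem}\label{thm:P}\hfill
\begin{itemize}
\item[(a)] Each simple object of $\calP$ has a unique balanced shift. If $L$, $L'$ are balanced, then $\Ext^1(L,L'\la-a\ra)=0$ for $a\leqslant0$.
\item[(b)] Any morphism $Q\to Q'[i]$ with $Q,Q'\in\calP$ and $i>0$ is killed by an epimorphism onto $Q$ in $\calP$.
\item[(c)] If $L$ is balanced and $n\geqslant1$, then the subquotient $\ker\xi_{[1,n]}\big/\sum_{|J|=n-1}\ker\xi_J$ of $N^{\otimes n}\otimes L$ has weights $\geqslant1-n$.
\end{itemize}
\end{theorem}

\subsection{A lemma on hyperplane classes}
Let $Z$ be a variety, and let $W\subset\bbP_1\times\dots\times\bbP_n\times Z$ be closed, where the $\bbP_i$ are projective spaces. Let $f:W\to Z$ be the projection. Let $\calM$ be a perverse sheaf on $W$ which underlies a pure Hodge module, and set $H^d={}^p\!H^d(f_*\calM)$. Let $c_i:H^d\to H^{d+2}$ be the hyperplane class of $\bbP_i$, and let $c_J=\prod_{i\in J}c_i$.

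\begin{lemma}\label{lem:H}
If $d\leqslant-n$, then in $H^d$ we have $\ker c_{[1,n]}=\sum_{|J|=n-1}\ker c_J$.
\end{lemma}

\begin{proof}
Let $W_i\subset W$ be the preimage of a general hyperplane of $\bbP_i$, and let $W_J=\bigcap_{i\in J}W_i$. The complex $\calM_J=\calM|_{W_J}[-|J|]$ is perverse and pure. Set $H^d_J={}^p\!H^d(f_*\calM_J)$. The restriction and Gysin maps $r_J:H^d\to H_J^{d+|J|}$ and $g_J:H^d_J\to H^{d+|J|}$ satisfy $g_Jr_J=c_J$.

We claim that $\ker r_J=\ker c_J$. Suppose that $J=\{i\}$. The decomposition theorem \cite{Sa} for $W\to\bbP_i\times Z$ reduces us to the case $W\subset\bbP_i\times Z$. If $d<0$, then $c_i$ is injective on $H^d$ by the relative hard Lefschetz theorem. If $d\geqslant0$, then $g_J$ is injective on $H_J^{d+1}$ by Artin vanishing. This proves the claim for $|J|=1$. In general, suppose that $c_Jc_i$ kills a subobject, with $i\notin J$. By induction, so does $r_Jc_i=c_ir_J$. By the first case, applied to $\calM_J$, so does $r_{J\cup\{i\}}$. The claim follows.

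By Verdier duality we also have $\im g_J=\im c_J$. Hence $H_J=\im r_J\oplus\ker g_J$. The restriction maps $H_J\to H_{J\cup\{i\}}$ preserve both summands.

Let $U=W\setminus\bigcup_iW_i$. The extension by zero of $\calM|_U$ is filtered by the $\calM_J$. The resulting spectral sequence degenerates at $E_2$ for weight reasons, and $H^k_J$ contributes to ${}^p\!H^k(f_!(\calM|_U))$. This vanishes for $k<0$, because $U\to Z$ is affine. So the complex $\bigoplus_JH_J^{d+|J|}$, graded by $|J|$, is exact wherever $d+|J|<0$. The same holds for its direct summand $\bigoplus_JH^d/\ker c_J$, which is therefore exact at $|J|=n-1$. This summand is a quotient of the acyclic complex $\bigoplus_JH^d$. So the subcomplex $\bigoplus_J\ker c_J$ is exact at $|J|=n$.
\end{proof}

\subsection{The Radon transform}
We now prove Theorem \ref{thm:P}. The restriction of a simple object to $S^\circ$ is a direct sum of conjugate simple objects. So (a) and (c) reduce to $S^\circ$, and so does (b) by induction from $S^\circ$ to $S$. Assume from now on in this section that $S$ is connected.

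Let $\check S$ be the dual group. Let $\Sat$ be the additive monoidal category of semisimple equivariant complexes on its affine Grassmannian. Let $\calB=\Bun_{\check S}(\bbP^1)$. Its points $u_\lambda:\calB_\lambda\to\calB$ are indexed by the dominant weights of $S$, and each finite order ideal $\Gamma$ gives an open substack $\calB_\Gamma$. Let $IC_\lambda$ be the intersection complex of $\calB_\lambda$. Set $T_\lambda=V_\lambda\otimes\bbC[\fs]$. We use the following facts; see also \cite[\S4]{SVV}.
\begin{itemize}
\item[(i)] The derived Satake equivalence \cite{BF,AG} is a monoidal equivalence from the category of graded free equivariant $\bbC[\fs]$-modules to $\Sat$. It takes $V\otimes\bbC[\fs]\la a\ra$ to $\calS_V[a]$. Thus $D=K^b(\Sat)$.
\item[(ii)] The simple perverse sheaves in $\Sat$ and the $IC_\lambda$ are parity complexes \cite{KT}. The ring $R_\lambda=H^\bullet(\calB_\lambda)$ is a polynomial ring in even degrees, finite and free over $R=H^\bullet(B\check S)=\bbC[\fs]^S$. Here $R$ acts through the fiber at $\infty\in\bbP^1$.
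\item[(iii)] The Hecke action $\star$ of $\Sat$ at $0\in\bbP^1$ preserves semisimple complexes and commutes with Verdier duality. The Radon transform $\Rad T=T\star u_{0*}\bbC[\dim\calB_0]$ is fully faithful on equivariant complexes. It takes the extension by zero of the constant sheaf on the orbit $\lambda$ to a shift of $u_{\lambda*}\bbC$, of parity independent of $\lambda$ \cite{Laf,Y}.
\end{itemize}

\step{1}{We describe the extension algebra of $\calB_\Gamma$.}
On $\calB_\Gamma$, set $I=\bigoplus_{\lambda\in\Gamma}IC_\lambda$, $B=\End^\bullet(I)^{\mathrm{op}}$ and $\Phi=\Hom^\bullet(I,-)$. The algebra $B$ is non-negatively graded, and its degree $0$ part is spanned by the idempotents $1_\lambda$. Let $L_\lambda$ be the corresponding simple modules, in degree $0$. Set $\Delta_\lambda=\Phi(u_{\lambda*}\bbC[\dim\calB_\lambda])$.

By (ii), the algebra $B$ is finite and free over $R$. The $R_\lambda$-module $1_\nu\Delta_\lambda$ is free. It is zero unless $\nu\leqslant\lambda$, and has rank one if $\nu=\lambda$. If all costalks of a complex $\calF$ have the same parity, then $\Phi\calF$ is filtered by shifts of the $\Delta_\nu$. In particular, the kernel of $B1_\lambda\to\Delta_\lambda$ is filtered by shifts of the $\Delta_\nu$ with $\nu>\lambda$. Hence $\Delta_\lambda$ has a finite projective resolution whose higher terms involve only weights $\nu>\lambda$. The module $\Delta_\lambda\otimes_{R_\lambda}\bbC$ is thus perfect. It contains $L_\lambda$ once, and its other factors are lower. So $B$ has finite global dimension.

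Verdier duality gives an $R$-linear anti-automorphism of $B$ fixing each $1_\lambda$. Hence $Q^\circledast=\RHom_R(Q,R)$ is a duality on $D^b(B)$. We have
\begin{equation}\label{eq:orth}
\Ext^{>0}_B(\Delta_\lambda,\Delta_\nu^\circledast)=0.
\end{equation}
Indeed, this follows from the resolution of $\Delta_\lambda$ unless $\nu>\lambda$. In that case duality exchanges the roles of $\lambda$ and $\nu$.

\step{2}{We construct an equivalence $F:D_\Gamma\to D^b(B)$.}
Here $D_\Gamma\subset D$ is generated by the shifts of the $T_\lambda$ with $\lambda\in\Gamma$. Set $F(T)=\Phi(\Rad T)$ on sums of these shifts. By (ii) and (iii), the module $F(T_\lambda)$ has a submodule which is a shift of $\Delta_\lambda$, and the quotient is filtered by shifts of lower $\Delta_\nu$. By adjunction,
$$1_\nu F(T_\lambda)=\Hom^\bullet\big(u_0^*(\calS_{V_\lambda^*}\star IC_\nu),\bbC[\dim\calB_0]\big).$$
The first argument is a sum of shifted constant sheaves on $B\check S$. So Verdier duality gives $F(T_\lambda)^\circledast\simeq F(T_\lambda)$. By \eqref{eq:orth}, there are no higher extensions between the modules $F(T)$.

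If $\Ext_B^{>0}(\Phi\calF,\Phi\calG)=0$, then $\Hom^\bullet(\calF,\calG)=\Hom_B(\Phi\calF,\Phi\calG)$. To see this, lift a projective cover of $\Phi\calF$ to a map from a semisimple complex to $\calF$, take the fiber, and use induction on the projective dimension. By (iii), it follows that $F$ is fully faithful, and extends to a fully faithful functor on $D_\Gamma$. Its image contains each $\Delta_\lambda$, so it is an equivalence.

The functor $F_\lambda=1_\lambda F$ does not depend on $\Gamma$, and it vanishes on $D_\Gamma$ if $\lambda\notin\Gamma$. So the standard t-structures of the categories $D^b(B)$ glue to a t-structure $t'$ on $D$. Since $F$ is $R$-linear, $D_\calN$ corresponds to the complexes with finite dimensional cohomology.

\step{3}{We prove $\mathrm{(a)}$ and $\mathrm{(b)}$.}
Let $\beta_0=\kappa^*\RHom(-,\bbC[\fs])$. Both $\beta_0$ and $\circledast$ fix each $T_\lambda$, so their composite is an autoequivalence fixing each $T_\lambda$. Up to a fixed grading shift, $\Delta_\lambda$ is the projection of $T_\lambda$ to the left orthogonal of $D_{<\lambda}$. So the composite fixes $\Delta_\lambda$. Therefore it is t-exact for $t'$, and it fixes the top $L_\lambda$ of $\Delta_\lambda$.

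Let $d$ and $r$ be the dimension and rank of $S$, and let $m=(d-r)/2$. We have $L_\lambda^\circledast=L_\lambda[-r]\la d+r\ra$ and $\beta=\beta_0[d]\la-2d\ra$. Hence $\beta$ fixes $L_\lambda[m]\la-m\ra$. We shift $F$ so that $\beta L_\lambda\simeq L_\lambda$.

Let $0\neq Q\in\calP$, and let $b$ be its top degree for $t'$. A simple quotient $L_\lambda\la a\ra$ of $H^b(Q)$ gives a subobject $L_\lambda\la-a\ra$ of the lowest cohomology $H^{-b}(\beta Q)$. We get a nonzero map $Q\to\beta Q[-2b]\la2a\ra$. Since $\beta Q\in\calP$, this forces $b\leqslant0$. The same holds for $\beta Q$, so $Q$ lies in the heart of $t'$. Two bounded t-structures with nested hearts are equal. Thus $\calP$ is the union over $\Gamma$ of the categories of finite dimensional graded $B$-modules, and the $L_\lambda$ are the balanced simple objects.

Part (a) follows from the positivity of the grading of $B$. For (b), take the quotient of a projective cover of $Q$ by its elements of large degree.

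\step{4}{We prove $\mathrm{(c)}$.}
Let $c$ be the first Chern class of the determinant line bundle for the adjoint representation. It is relatively ample and additive under convolution. So it gives a tensor derivation of degree $2$ of the functor $V\mapsto V\otimes\bbC[\fs]$, that is, an $S$-linear endomorphism of $\fs$. By ampleness this is a nonzero scalar on each simple factor. After rescaling the factors in (i), we have $c=\xi$ modulo the center of $\fs$. The central part acts on $N^{\otimes n}\otimes L_\nu$ through $R_{>0}$, hence by zero.

Let $\calF=\calS_{N^*}\star\dots\star\calS_{N^*}\star IC_\lambda$, with $n$ Hecke factors. By adjunction,
$$F_\lambda(N^{\otimes n}\otimes L_\nu)=\Hom_B(\Phi\calF,L_\nu).$$
Since $\calF$ is self-dual, this is the multiplicity space of $IC_\nu$ in $\bigoplus_d{}^p\!H^d\calF$, graded by $d$. Up to sign, the $\xi_i$ act by the classes $c_i$ of the $n$ factors.

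The translation group of $\mathbb A^1\subset\bbP^1$ is contractible and preserves each $\calB_\nu$. So each translation acts on constructible complexes by a functor isomorphic to the identity. We may therefore perform the $n$ modifications at distinct points, without changing $\calF$ or the $c_i$. Then $\calF$ is the direct image of a pure perverse sheaf on a fiber product of $n$ stacks which are projective over $\calB$, and $c_i$ is relatively ample on the $i$-th one. Now apply Lemma \ref{lem:H} on smooth affine charts of $\calB$. It shows that $F_\lambda$ of the subquotient in (c) vanishes in degrees $\leqslant-n$, for every $\lambda$. \qed

\section{Clifford modules}

\subsection{The t-structure}
Let $S$ be reductive, possibly disconnected. Let $(X,\Omega)$ be a symplectic representation of $S$ which has an $S$-stable Lagrangian subspace $N$. Let $\mu$ be its moment map. Let $\Cl$ be the $\bbC[\fs]$-algebra generated by $X$ in degree $1$, with the relations $x^2=\mu(x)$.

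Let $\calD$ be the bounded derived category of finitely generated graded equivariant $\Cl$-modules with cohomology supported on $\calN$. It is the category of modules over the monad
$$\Cl\otimes_{\bbC[\fs]}-\;=\;\bigoplus_n\Lambda^nX\otimes(-)\la-n\ra$$
on $D_\calN$. This monad is t-exact. So $\calD$ has a bounded t-structure for which the forgetful functor to $D_\calN$ is t-exact. Its heart $\calA$ is the category of $\Cl$-modules in $\calP$, and has finite length. The duality $\bbD$ lifts to $\calA$, through the anti-involution of $\Cl$ which fixes the generators. A simple object of $\calA$ is \emph{balanced} if its class in the Grothendieck group of $\calP$ is fixed by $\beta$. If $M$ is balanced, so is $\bbD M$.

A \emph{quaternionic structure} is an antilinear map $\bfj:X\to X$ such that
$$\bfj^2=-1,\quad\bfj(sx)=\kappa(s)\bfj(x),\quad\Omega(\bfj x,\bfj y)=\overline{\Omega(x,y)},\quad\Omega(x,\bfj x)\neq0\ \text{ for }x\neq0.$$
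Then $N'=\bfj N$ is an $S$-stable Lagrangian complement of $N$. Any such complement arises in this way, from a Hermitian metric on $N$ invariant under the maximal compact subgroup. The pair $(\kappa,\bfj)$ is an antilinear automorphism of $(S,\Cl)$. The duality $\beta_\bfj=\bfj^*\bbD$ of $\calA$ lifts $\beta$.

Fix $\bfj$. The spaces $N$ and $N'$ generate exterior subalgebras of $\Cl$. We give $\Cl$ a second grading, the \emph{charge}, with $N$ in charge $1$ and $N'$ in charge $-1$. For $L\in\calP$, let $Z(L)$ be the module induced from $L$ with $N'$ acting by zero. Let $Z'(L)$ be the module coinduced from $L$ with $N$ acting by zero. In charge $n$, the canonical map $Z(L)\to Z'(L)$ is a nonzero multiple of
\begin{equation}\label{eq:shap}
\Lambda^n\xi:\Lambda^nN\otimes L\la-n\ra\to\Lambda^nN\otimes L\la n\ra.
\end{equation}
Let $M(L)$ be its image. It has the same support as $L$.

\subsection{Purity}
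\begin{theorem}\label{thm:A}\hfill
\begin{itemize}
\item[(a)] $L\mapsto M(L)$ is a bijection from the simple objects of $\calP$ to those of $\calA$.
\item[(b)] $M(L)$ is balanced if and only if $L$ is. If $M$ is balanced, then $\beta_\bfj M\simeq M$ for every quaternionic structure $\bfj$.
\item[(c)] If $M$, $M'$ are balanced, then $\Hom_\calD(M,M'[i]\la-a\ra)=0$ for $a<i$.
\end{itemize}
\end{theorem}

\begin{proof}
Since $N$ and $N'$ act nilpotently, a nonzero module has nonzero $N'$-invariants and nonzero $N$-coinvariants. Let $L$ be simple. It is the $N'$-invariant part of $Z'(L)$ and the $N$-coinvariant part of $Z(L)$. So $M(L)$ is the unique simple submodule of $Z'(L)$ and the unique simple quotient of $Z(L)$. Any simple module is a quotient of some $Z(L)$. This proves (a).

The functor $\beta_\bfj$ exchanges $N$-coinvariants and $N'$-invariants. So $\beta_\bfj M(L)\simeq M(\beta L)$. At most one grading shift of a simple module is balanced, and this notion does not involve $\bfj$. This proves (b).

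\step{1}{We prove $\mathrm{(c)}$ for $i=1$.}
Let $M=M(L)$, and let $K$ be the kernel of $Z(L)\to M$. By \eqref{eq:shap}, the charge $n$ part of $K/NK$ is the sign-isotypic part of the subquotient in Theorem \ref{thm:P}(c), shifted by $\la-n\ra$. Hence $K/NK$ has weights $\geqslant1$.

Let $M'=M(L')$ and $a\leqslant0$. The group $\Ext^1(M,M'\la-a\ra)$ is the direct sum of the groups of charge-graded extensions
$$0\to M'\la-a\ra\to E\to M\to0$$
in which $L$ has charge $0$ and $L'$ has some charge $m$. The duality $\beta_\bfj$ preserves the charge and exchanges the roles of $M$ and $M'$. So we may assume that $m\geqslant0$. By Theorem \ref{thm:P}(a), the charge $0$ part of $E$ splits in $\calP$. It is killed by $N'$, so $Z(L)\to M$ lifts to $E$. The lift restricts to a map $K\to M'\la-a\ra$. If this map were nonzero, it would give a surjection $K/NK\to L'\la-a\ra$, which is impossible. So the extension splits.

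\step{2}{We prove $\mathrm{(c)}$ in general.}
Let $f:Q\to Q'[i]$ with $Q,Q'\in\calA$ and $i>0$. By Theorem \ref{thm:P}(b), an epimorphism $Q_1\to Q$ in $\calP$ kills the image of $f$ in $D_\calN$. Then the epimorphism $\Cl\otimes_{\bbC[\fs]}Q_1\to Q$ kills $f$. Hence
\begin{equation}\label{eq:real}
\calD=D^b(\calA).
\end{equation}
Now let $f:M\to M'[i]\la-a\ra$ with $i\geqslant1$. Choose an epimorphism $E\to M$ of minimal length which kills $f$. Then $E$ has simple top. By Step 1, its kernel $K'$ has only factors $M''\la-b\ra$ with $M''$ balanced and $b\geqslant1$. The map $f$ comes from $\Hom(K',M'[i-1]\la-a\ra)$. This group is zero for $a<i$, by induction on $i$. The case $i\leqslant0$ is clear.
\end{proof}

\subsection{Koszul duality}
Assume now that $\mu$ is flat, and set $Y=\mu^{-1}(0)$. The algebra $\Cl$ is the enveloping algebra of the Lie superalgebra $X\oplus\fs^*$. Its Chevalley-Eilenberg algebra is the Koszul complex of $\mu$, a resolution of $\bbC[Y]$. Here we regrade, so that a class of cohomological degree $i$ and internal degree $d$ has degree $i+d$ and weight $-d$. Let $\{1\}$ be the shift of the weight. Consider the functor $\calK(Q)=\RHom_\Cl(\bbC,Q)$, and write $\calF^\vee=\RHom(\calF,\calO_Y)$.

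\begin{lemma}\label{lem:K}
The functor $\calK$ is an equivalence from $\calD$ to the category of graded coherent complexes on $[Y/S]$ with nilpotent singular support. We have
$$\calK(Q[i]\la-a\ra)=\calK(Q)[i-a]\{a\},\quad\calK(V\otimes Q)=V\otimes\calK(Q),\quad\calK(\bbD Q)=\calK(Q)^\vee,\quad\calK(\bbC)=\calO_Y.$$
\end{lemma}

\begin{proof}
By Koszul duality \cite[\S2.12]{BGS}, the functor $E=\RHom_\Cl(-,\bbC)$ is an anti-equivalence between the categories of complexes which are bounded below and locally finite for the internal grading and for the weight. The derived fiber at $0$ of $E(Q)$, as a complex on $X$, is $\RHom_{\bbC[\fs]}(Q,\bbC)$. By Nakayama's lemma, $E(Q)$ is bounded and coherent if and only if $Q$ is.

By local duality, the graded dual of $\bbD Q$ is the local cohomology of $Q$ at $0\in\fs$. So
$$E(\bbD Q)=\RHom_\Cl(\bbC,Q)=\RHom(E(Q),E(\bbC))=E(Q)^\vee.$$
This gives the equivalence and the formulas, without support conditions. Finally, the central subalgebra $\bbC[\fs]$ acts by the cohomological operators which define singular support \cite{AvB,AG}. So the singular support of $\calK(Q)$ is nilpotent if and only if $Q$ is supported on $\calN$.
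\end{proof}

For a balanced simple module $M$, set $\calE_M=\calK(M)$. Let $A=\bigoplus_{M,M'}\Hom(\calE_M,\calE_{M'})$, the morphisms being taken on $[Y/S]$. This is a graded algebra with an idempotent for each $M$.

\begin{proposition}\label{prop:E}\hfill
\begin{itemize}
\item[(a)] $\calE_M$ is a maximal Cohen-Macaulay sheaf, and $\Ext^{>0}(\calE_M,\calE_{M'})=0$.
\item[(b)] $A$ is non-negatively graded, $A_0$ is spanned by the idempotents, and $A$ is Koszul.
\item[(c)] The $\calE_M$ generate $\IndCoh_\Nilp([Y/S])$.
\item[(d)] Write $Y=X^S\times Y_1$. Then $\calE_M$ is pulled back from $Y_1$.
\end{itemize}
\end{proposition}

\begin{proof}
By Theorem \ref{thm:A}(c), we have $\Hom(\calE_M,\calE_{M'}[k]\{a\})=0$ for $k>0$ and all $a$. An irreducible representation $V$, with the trivial action of $\Cl$, is a balanced simple module, and $\calE_V=V\otimes\calO_Y$. Thus $\calE_M$ has no cohomology in positive degrees. Neither has $\calE_M^\vee=\calE_{\bbD M}$. Since $Y$ is Gorenstein, both are maximal Cohen-Macaulay sheaves. This proves (a).

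There are no negative extensions between sheaves. So $\Hom(M,M'[i]\la-a\ra)=0$ unless $i=a$, and by \eqref{eq:real} the algebra $A$ is the Yoneda algebra of the simple objects of $\calA$. The injective hull of $M$ in the ind-completion of $\calA$ represents the simple $A$-module attached to $M$. By Theorem \ref{thm:A}(c), it has a filtration whose $k$-th layer is a sum of objects $M'\la k\ra$. This filtration gives a linear projective resolution of the simple module. This proves (b).

The category in (c) is generated by coherent complexes \cite{AG}. These may be taken graded, because the map $Y\to[Y/\mathbb G_m]$ is smooth and affine. So (c) follows from Lemma \ref{lem:K}. Finally, $X^S$ generates a nilpotent ideal of $\Cl$, so it kills $M$. This proves (d).
\end{proof}

\section{The character stack}

\subsection{Canonical sheaves}\label{sec:can}
Let $\bfR=\Hom(\pi_1(C),\check G)$ and $\bfZ=\bbC[\bfR]^{\check G}$. Since $g\geqslant2$ and $\check G$ is semisimple, $\bfR$ is a complete intersection of dimension $(2g-1)\dim\check G$, see \cite{Li}. So $\Loc=[\bfR/\check G]$ is a classical Gorenstein stack. Its closed points are the semisimple representations.

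Let $\sigma$ be semisimple. Define $S$, $X=X_\sigma$ and $Y=Y_\sigma$ as in the introduction. An Euler characteristic computation gives $X\simeq\check{\mathfrak g}^{\oplus(2g-2)}\oplus\fs^{\oplus2}$ as a representation of $S$. A symplectic representation is determined by the underlying representation, so $X$ has an $S$-stable Lagrangian.

The formal neighborhoods of $\sigma$ in $\Loc$ and of $0$ in $[Y/S]$ are isomorphic \cite{GM}, \cite[\S10]{Si2}. In particular $\mu$ is flat, by a dimension count, and \S3 applies. By \cite{AHR} and Luna's fundamental lemma, there is a \emph{chart} at $\sigma$. By this we mean a pointed affine scheme $U$, \'etale over $\operatorname{Spec}\bfZ$ and over $Y/\!/S$, with an isomorphism between the pullbacks of $\Loc$ and $[Y/S]$ to $U$ which induces the identity on $S$ and $X$. Call this common pullback $\Loc_U$. Let $\widehat\Loc_\sigma$ be the base change of $\Loc$ to the completion of $\bfZ$ at $\sigma$.

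\begin{lemma}\label{lem:rigid}\hfill
\begin{itemize}
\item[(a)] Up to isomorphism, there is a unique coherent sheaf $\widehat\calE_{\sigma,M}$ on $\widehat\Loc_\sigma$ which has a good filtration, for the ideal of $\sigma$, with associated graded $\calE_M$.
\item[(b)] A connected algebraic group of $S$-linear automorphisms of $X$ which preserves $Y$ fixes the isomorphism class of $\calE_M$.
\end{itemize}
\end{lemma}

\begin{proof}
Both claims follow from the vanishing of $\Ext^1(\calE_M,\calE_M)$ in all weights. For (a), existence is given by a chart. Given another sheaf, split its filtration $S$-equivariantly, and compare the two module structures on the completion of $\calE_M$. The lowest term of their difference is a $1$-cocycle, hence a coboundary. So it is removed by an automorphism which is close to the identity. The process converges on each isotypic component. For (b), a rigid graded module has an open orbit in the scheme of module structures. So the isomorphism class is locally constant on the group.
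\end{proof}

An object of $\Coh_\Nilp(\Loc)$ is \emph{canonical} if its pullback to each $\widehat\Loc_\sigma$ is a direct sum of sheaves $\widehat\calE_{\sigma,M}$. It is then a maximal Cohen-Macaulay sheaf. By Proposition \ref{prop:E}, the $\widehat\calE_{\sigma,M}$ are pairwise non-isomorphic, have local endomorphism rings, and have no higher extensions.

\begin{lemma}\label{lem:gen}
The pullbacks of the $\calE_M$ generate $\IndCoh_\Nilp(\Loc_U)$. So do the pullbacks of any set of generators of $\IndCoh_\Nilp(\Loc)$.
\end{lemma}

\begin{proof}
First, the two stacks define the same nilpotent locus in the stack of singularities of $\Loc_U$. Indeed, a point of the stack of singularities is a pair $(x,\xi)$, where $\xi$ is an infinitesimal automorphism of $x$. If $\xi$ is nilpotent, then a Jacobson-Morozov cocharacter contracts $(x,\xi)$ to a point of the zero section. If not, then some invariant polynomial of positive degree does not vanish at $\xi$. So the nilpotent locus is the common zero set of the functions of positive degree, which is an intrinsic description.

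Next, the two maps from $\Loc_U$ are \'etale and affine. Their direct image functors are conservative and preserve nilpotent singular support \cite{AG}. So their inverse image functors preserve generating sets.
\end{proof}

Let $\calT\in\Coh_\Nilp(\Loc)$. By the lemma, its pullback to $\Loc_U$ is given by a bounded complex of finitely generated projective modules over the base change $A_U$ of $A$. On $\widehat\Loc_\sigma$, it is a bounded \emph{minimal} complex of sums of sheaves $\widehat\calE_{\sigma,M}$, meaning that the differentials lie in the radical. Let $m^k(\calT;\sigma,M)$ be the multiplicity of $\widehat\calE_{\sigma,M}$ in degree $k$.

\subsection{Rotation of the Higgs field}
Fix a Cartan involution $\kappa$ of $\check G$. It acts antiholomorphically on $\Loc$, and gives antilinear maps $\kappa:X_\sigma\to X_{\kappa\sigma}$.

\begin{proposition}\label{prop:rot}
Let $\sigma$ be semisimple. After conjugating it, there are a continuous path of semisimple representations $\sigma_\theta$, $\theta\in[0,\pi]$, and a continuous family of symplectic isomorphisms $\tau_\theta:X_\sigma\to X_{\sigma_\theta}$, such that
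\begin{itemize}
\item[(a)] each $\sigma_\theta$ has centralizer $S$, the group $S$ is $\kappa$-stable, and $\tau_\theta$ is $S$-linear,
\item[(b)] $\sigma_0=\sigma$, $\tau_0=1$ and $\sigma_\pi=\kappa\sigma$,
\item[(c)] $\tau_\pi^{-1}\kappa$ is a quaternionic structure on $X_\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
By \cite{Co}, the flat bundle has a harmonic reduction to the compact group $\check G^\kappa$. Write its connection as $\nabla+\phi+\phi^*$, where $\nabla=\nabla'+\nabla''$ is unitary, $\phi$ has type $(1,0)$, and $\phi^*=-\kappa\phi$. The connections
$$D_\theta=\nabla+e^{i\theta}\phi+e^{-i\theta}\phi^*$$
are flat and harmonic, and $D_\pi=\kappa D_0$. Trivialize the fiber of the reduction at the base point. Let $\sigma_\theta$ be the monodromy of $D_\theta$, which is semisimple. A section of an associated bundle is $D_\theta$-flat if and only if it is killed by $\nabla$, $\phi$ and $\phi^*$, see \cite[\S1]{Si1}. This condition does not depend on $\theta$ and is $\kappa$-stable. So the same holds for the centralizer.

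The space $X_\sigma$ consists of the harmonic $1$-forms with values in the adjoint bundle. These are the sums $a+b$, with $a$ of type $(1,0)$ and $b$ of type $(0,1)$, such that
$$\nabla''a+[\phi,b]=0,\qquad\nabla'b+[\phi^*,a]=0.$$
Hence $\tau_\theta(a+b)=e^{i\theta/2}a+e^{-i\theta/2}b$ defines an isomorphism $X_\sigma\to X_{\sigma_\theta}$. It is $S$-linear. It preserves the symplectic form $\Omega(\alpha,\alpha')=\int_C(\alpha\wedge\alpha')$ given by the Killing form. Finally $\tau_\pi^{-1}$ is the Hodge star, so $\tau_\pi^{-1}\kappa=*\kappa$. This map has square $-1$ and conjugates $\Omega$, and $\Omega(\alpha,*\kappa\alpha)=-\|\alpha\|^2$.
\end{proof}

\begin{proposition}\label{prop:const}
Let $\calT\in\Coh_\Nilp(\Loc)$ with $\Ext^1(\calT,\calT)=0$. Then $m^k(\calT;\sigma_\theta,\tau_{\theta*}M)$ does not depend on $\theta$.
\end{proposition}

\begin{proof}
It is enough to prove local constancy, and the argument is the same near each value of $\theta$. So we work near $0$. Fix a chart $U$ at $\sigma$, and set $\Sigma=U\times_{Y/\!/S}X^S$, a smooth variety. By Proposition \ref{prop:E}(d) we have $A=\bbC[X^S]\otimes A_1$. The quotient of $A_U$ by the ideal generated by $(A_1)_{>0}$ is $\bigoplus_M\bbC[\Sigma]$.

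Let $Q$ be a complex of projective $A_U$-modules representing $\calT$. Let $Q_M$ be its base change to the factor $\bbC[\Sigma]$ labelled by $M$. This is a complex of vector bundles. At a point $y\in\Sigma$, the dimension of the $k$-th cohomology of its fiber is the multiplicity of $\calE_M$ in degree $k$ of the minimal complex of $\calT$ at $y$.

A constant vector field on $X^S$ extends to a derivation $\partial$ of $A_U$ which kills $A_1$. Lift $\partial$ to the terms of $Q$. The commutator of the lift with the differential has a class in $\Ext^1(Q,Q)$, which is zero by flat base change. So we may choose a lift commuting with the differential. It acts on the cohomology sheaves of $Q_M$. Their Fitting ideals are then stable under all vector fields, so they are locally free. Thus the multiplicities are locally constant on $\Sigma$.

For small $\theta$, the representation $\sigma_\theta$ has centralizer $S$. So it is the image of a point $y_\theta\in\Sigma$, up to conjugation by a continuous path in the centralizer of $S$ starting at $1$. The differential of the chart at $y_\theta$ gives an $S$-linear isomorphism $\ell_\theta:X_\sigma\to X_{\sigma_\theta}$ taking $Y_\sigma$ to $Y_{\sigma_\theta}$. It is continuous in $\theta$, with $\ell_0=1$. The completion of $\calE_M$ at $y_\theta$ has associated graded $\ell_{\theta*}\calE_M$. The map $\tau_\theta^{-1}\ell_\theta$ lies in the identity component of the group of $S$-linear automorphisms of $X$ preserving $Y$. By Lemma \ref{lem:rigid}, this completion is $\widehat\calE_{\sigma_\theta,\tau_{\theta*}M}$.
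\end{proof}

\subsection{Self-dual complexes}
For a coherent complex $\calT$ on $\Loc$, set $\beta\calT=\kappa^*R\mathcal Hom(\calT,\calO)$.

\begin{theorem}\label{thm:crit}
Let $\calT\in\Coh_\Nilp(\Loc)$. If $\beta\calT\simeq\calT$ and $\Ext^{>0}(\calT,\calT)=0$, then $\calT$ is canonical.
\end{theorem}

\begin{proof}
Fix $\sigma$, conjugated as in Proposition \ref{prop:rot}. By Lemmas \ref{lem:K} and \ref{lem:rigid}, the duality $\beta$ takes $\widehat\calE_{\sigma,M}$ to $\widehat\calE_{\kappa\sigma,\kappa_*\bbD M}$. It takes minimal complexes to minimal complexes and reverses the degrees. Using Proposition \ref{prop:const}, then Proposition \ref{prop:rot}(c) and Theorem \ref{thm:A}(b), we get
\begin{align*}
m^k(\calT;\sigma,M)&=m^{-k}(\calT;\kappa\sigma,\kappa_*\bbD M)\\
&=m^{-k}(\calT;\sigma,(\tau_\pi^{-1}\kappa)_*\bbD M)\\
&=m^{-k}(\calT;\sigma,M).
\end{align*}
Let $Q$ be the minimal complex of $\calT$ at $\sigma$. Suppose that it is nonzero, with top degree $b$. Then its lowest degree is $-b$, and $Q^{-b}\simeq Q^b$. Such an isomorphism is a chain map $Q\to Q[2b]$. It is not homotopic to zero, because the differentials lie in the radical. By flat base change $\Ext^{>0}(Q,Q)=0$, so $b=0$.
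\end{proof}

\section{Automorphic sheaves}

\subsection{The Langlands equivalence}
The global nilpotent cone is a conical Lagrangian in $T^*\Bun_G$. For each smooth point $b$ of it, let $\mathrm m_b$ be the microstalk functor on $\Shv$. By Appendix \ref{app}, it is t-exact and corepresented by a compact object $P_b$, and the $P_b$ generate $\Shv$. Since $\mathrm m_b$ is t-exact we have $P_b\in\Shv^{\leqslant0}$, hence
\begin{equation}\label{eq:silt}
\Ext^{>0}(P_b,P_{b'})=0.
\end{equation}
Fix a base point $x_0\in C$, and a square root of the canonical bundle of $C$. The latter trivializes the half twist in \cite{GLC}. We use the following results.

\begin{theorem}\label{thm:GL}\hfill
\begin{itemize}
\item[(a)] \cite{NY} The Hecke functors preserve $\Shv$ and are locally constant along the powers of $C$. They extend to an action $\star$ of $\QCoh(\Loc)$. The bundle $V\otimes\calO$ acts by the Hecke functor $\mathrm H_V$ at $x_0$, and the tautological action of $\pi_1(C)$ on it gives the monodromy.
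\item[(b)] \cite{GLC} There is a $\QCoh(\Loc)$-linear equivalence $\bbL:\Shv\to\IndCoh_\Nilp(\Loc)$. It takes the object which corepresents the Whittaker functional to $\calO$.
\item[(c)] \cite{NT} The Whittaker functional on $\Shv$ is a shift of a microstalk functor $\mathrm m_{b_0}$.
\end{itemize}
\end{theorem}

Set $W=P_{b_0}$. We normalize the shift of $\bbL$ by $\bbL W=\calO$. Set $\calT_b=\bbL P_b$, an object of $\Coh_\Nilp(\Loc)$.

\subsection{Hermitian duality}\label{sec:dual}
\begin{proposition}\label{prop:dual}
We have $\beta\calT_b\simeq\calT_b$.
\end{proposition}

\begin{proof}
Consider the Hermitian pairing $(\calF,\calG)=\Gamma_c(\Bun_G,\overline\calF\otimes\calG)$ on $\Shv$, where the bar is complex conjugation of the coefficients.

\step{1}{We have $(P_b,-)\simeq\RHom(P_b,-)$.}
Microstalks are defined over $\mathbb R$, so $\overline{P_b}\simeq P_b$. Let $E$ be a complex of vector spaces. By Proposition \ref{prop:micro}(c),
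$$\RHom((P_b,\calG),E)=\RHom(P_b,\bbD_E\calG)=\RHom(\mathrm m_b\calG,E),$$
naturally in $\calG$ and $E$. The claim follows from the Yoneda lemma.

\step{2}{We compute the pairing with $\calV\star W$.}
Let $\mathrm{Free}$ be the category of the bundles $V\otimes\calO$ on $\Loc$. Since $\Loc$ is classical, its mapping spaces are discrete.

Inversion on the Hecke stack, followed by complex conjugation, is an antilinear tensor autoequivalence of the Satake category. It takes each irreducible representation to its dual. So it is $\kappa^*$, up to an inner automorphism. Base change and the projection formula give
$$(\mathrm H_V\calF,\calG)\simeq(\calF,\mathrm H_{\kappa^*V}\calG).$$
This holds in families over the powers of $C$. So it is compatible with tensor products, morphisms of representations and monodromy. These generate all morphisms of $\mathrm{Free}$, because $\bbC[\bfR]$ is generated by matrix coefficients. By Step 1 for $W$, we get for $\calV\in\mathrm{Free}$
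\begin{equation}\label{eq:pair}
(\calV\star W,-)\simeq\RHom(W,\kappa^*\calV\star-)\simeq\RHom(\beta\calV\star W,-).
\end{equation}
This is natural in $\calV$ up to homotopy. By the Yoneda lemma, the mapping spaces between the functors in \eqref{eq:pair} are discrete. So it is an isomorphism of functors of $\calV$.

\step{3}{We conclude.}
By \eqref{eq:pair} and Step 1, we have
$$\RHom(\beta\calV,\calT_b)=(\calV\star W,P_b)=\overline{(P_b,\calV\star W)}=\overline{\RHom(\calT_b,\calV)}=\RHom(\beta\calV,\beta\calT_b),$$
functorially in $\calV\in\mathrm{Free}$. The objects of $\mathrm{Free}$ are compact projective generators of $\QCoh(\Loc)$. So the restricted Yoneda functor is fully faithful on coherent complexes, and $\calT_b\simeq\beta\calT_b$.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem A]
By \eqref{eq:silt}, Proposition \ref{prop:dual} and Theorem \ref{thm:crit}, each $\calT_b$ is canonical. In particular it is a sheaf, so $\Ext^{i}(P_b,P_{b'})=0$ for all $i\neq0$. The $P_b$ are compact generators. So $\Shv$ is the derived category of modules over the algebra
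$$\mathbf A=\bigoplus_{b,b'}\Hom(\calT_b,\calT_{b'}).$$
The functors $\mathrm m_b$ are t-exact and jointly conservative. So the perverse t-structure is the standard one, and $\Perv$ is the category of $\mathbf A$-modules. This proves (c).

The compact projective objects are the direct summands of finite sums of the $P_b$. Their images are canonical, by the Krull-Schmidt property on $\widehat\Loc_\sigma$. Conversely, let $\calE$ be canonical. Then $\Ext^{i}(\calT_b,\calE)=0=\Ext^i(\calE,\calT_b)$ for $i\neq0$, as one checks after completion at each $\sigma$. So $\calE$ is a perfect complex of $\mathbf A$-modules which, together with its dual, lies in degree $0$. Thus it is a finitely generated projective module. This proves (a), and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Each $\Hom(\calT_b,\calT_{b'})$ is a finite $\bfZ$-module. So a simple $\mathbf A$-module is killed by a maximal ideal $\mathfrak m_\sigma$ of $\bfZ$, and its microstalks are finite dimensional. By Proposition \ref{prop:micro}(d), the simple objects of $\Perv$ are exactly the irreducible constructible perverse sheaves with nilpotent singular support.

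The block of $\sigma$ consists of the modules on which $\mathfrak m_\sigma$ is locally nilpotent. These are modules over the completion of $\mathbf A$ at $\sigma$. By Lemma \ref{lem:gen}, each $\widehat\calE_{\sigma,M}$ lies in the thick subcategory generated by the completions of the $\calT_b$. So it is a direct summand of one of them. Therefore the completion of $\mathbf A$ is Morita equivalent to that of $A$. The block is thus the category of $A$-modules which are torsion for the maximal graded ideal of $\bbC[Y]^S$. The algebra $A$ is Koszul by Proposition \ref{prop:E}(b), and the representation $X$ depends only on $g$ and $S\subset\check G$. This proves (b).

The simple objects $IC_M$ of the block are indexed by the balanced simple Clifford modules $M$. By Theorem \ref{thm:A}, these are the $M(L(e,\rho))$ with $L(e,\rho)$ balanced. An $\mathfrak{sl}_2$-triple in $\fs$ is the same as an Arthur parameter $\psi$ extending $\sigma$, and its centralizer is $S_\psi$. This proves (a).

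The multiplicity of $IC_{M'}$ in ${}^p\!H^k(\mathrm H_VIC_M)$ is the dimension of
$$\Ext^k(V^*\otimes\calE_{M'},\bbL IC_M)=\Ext^k(\calK(V^*\otimes M'),\bbL IC_M).$$
Here we view $\bbL IC_M$ as a simple $A$-module. A composition factor $M''\la a\ra$ of $V^*\otimes M'$ gives the term $\calE_{M''}[a]\{-a\}$. It contributes a line in degree $a$ if $M''=M$, and nothing otherwise. The weight of this line is determined by $a$, so there are no cancellations. This proves the formula in (c). The vanishing follows from the supports of $M$ and $M'$.

Finally, let $e'=e$, and restrict to the orbit $O$ of $e$. By \eqref{eq:shap}, we have $M(L)|_O=\Lambda(N/\ker\xi)\otimes L|_O$. In the charge-graded Grothendieck group of $O$, the class of the first factor has constant term $1$, so it is not a zero divisor. Hence the multiplicity is $[V^*\otimes L(e,\rho'):L(e,\rho)\la k\ra]$. The reductive part of the stabilizer of $e$ in $S\times\mathbb G_m$ is $S_\psi\times\mathbb G_m$. The second factor acts on $V$ through the torus of $SL_2$, and with the same weight on the fibers of all balanced simple objects. So the multiplicity is $\dim\Hom_{S_\psi}(\rho',V_k\otimes\rho)$.
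\end{proof}

\appendix
\section{Reminders on microstalks}\label{app}

\subsection{Sheaves with Lagrangian singular support}
Let $\mathcal Z$ be a smooth complex algebraic stack, locally of finite type. Let $\Lambda\subset T^*\mathcal Z$ be a closed conical algebraic Lagrangian. Let $\Shv_\Lambda$ be the derived category of all sheaves of complex vector spaces with singular support in $\Lambda$. For a complex of vector spaces $E$, set $\bbD_E\calG=R\mathcal Hom(\calG,\omega_{\mathcal Z}\otimes E)$.

Let $b=(z,\zeta)$ be a smooth point of $\Lambda$ on a smooth chart. Choose a holomorphic function whose differential meets $\Lambda$ transversally at $b$. The \emph{microstalk} $\mathrm m_b$ is the stalk at $z$ of its vanishing cycles, with the perverse normalization. The following facts are standard, see \cite[\S\S7.5, 8.6, 10.3]{KS}, and \cite{N,AGK1} for sheaves with infinite dimensional stalks.

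\begin{proposition}\label{prop:micro}\hfill
\begin{itemize}
\item[(a)] $\Shv_\Lambda$ is presentable. It is stable under limits, colimits, perverse truncations and the functors $\bbD_E$.
\item[(b)] The functors $\mathrm m_b$ commute with limits and colimits, are t-exact, and are jointly conservative. In particular they are corepresented by compact generators.
\item[(c)] We have $\mathrm m_b\bbD_E\calG\simeq\RHom(\mathrm m_b\calG,E)$, naturally in $\calG$ and $E$.
\item[(d)] An object of the heart is constructible if and only if its microstalks are finite dimensional.
\end{itemize}
\end{proposition}

In (c), Poincar\'e-Lefschetz duality relates the microstalks at $(z,\zeta)$ and $(z,-\zeta)$. These are identified by multiplying the function by $e^{i\theta}$, for $\theta\in[0,\pi]$.

\end{document}
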